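\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\st}{\mathrm{star}}
\newcommand{\lk}{\mathrm{link}}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\s}{\mathfrak{s}}

\title{Quasi-isometries of graph products with arbitrary infinite vertex-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify up to quasi-isometry the graph products of infinite finitely generated groups over \emph{join-rigid} graphs, a class that contains the cycles of length at least five and almost every finite graph. Two such products are quasi-isometric if and only if some isomorphism between the graphs matches the vertex-groups up to bi-Lipschitz equivalence. Nothing else is assumed about the vertex-groups. The classification follows from a rigidity theorem: every quasi-isometry is at bounded distance from a unique isomorphism between the associated quasi-median graphs. For join-rigid graphs, this answers a question of Abbott, Genevois and Mart\'inez-Pedroza. It also shows that any group quasi-isometric to such a product acts on its quasi-median graph. The proof uses neither quasiflats nor asymptotic cones.
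\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finite graph and $\mathcal G=\{G_u\}$ a collection of groups indexed by its vertices. The \emph{graph product} $\Gamma\mathcal G$ is obtained from the free product of the $G_u$ by making $G_u$ and $G_v$ commute whenever $u$ and $v$ are adjacent \cite{Green}. When all the vertex-groups are infinite cyclic, it is the right-angled Artin group $A(\Gamma)$. This article is concerned with the following problem.
\begin{description}
\item[(Recognition problem)] Does the large-scale geometry of $\Gamma\mathcal G$ remember the graph $\Gamma$, and what does it remember about the vertex-groups?
\end{description}
For right-angled Artin groups, the answer depends on the graph. Trees of diameter at least three all give quasi-isometric groups \cite{BN}. On the other hand, the graph is remembered among atomic graphs \cite{BKS}, and more generally among graphs for which $\mathrm{Out}(A(\Gamma))$ is finite \cite{HuangI}. Further families are classified in \cite{HuangII,Margolis}. For arbitrary vertex-groups, Escalier and Horbez have studied the analogous problems for measure equivalence \cite{EH} and for isomorphisms \cite{EH2}.

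Abbott, Genevois and Mart\'inez-Pedroza \cite{AGM} deduce from Huang's work that quasi-isometries of right-angled Artin groups coarsely preserve the cosets of maximal join subgroups, and they extract a homotopy invariant from this fact. For general graph products of infinite groups, they obtain an invariant of commensurability. They ask \cite[Section~6]{AGM} whether quasi-isometries preserve maximal join subgroups in this generality. The difficulty is that the rigidity theorems of \cite{BKS,HuangI}, like those of \cite{BHS}, start from quasiflats of top dimension. There is no top dimension when a vertex-group is, for instance, $\mathbb Z\wr\mathbb Z$.

We solve the recognition problem, with no restriction on the infinite vertex-groups, for the following graphs. All subgraphs are induced. A \emph{join} is a subgraph whose vertices can be split into two non-empty parts with all possible edges between them.

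\begin{definition}
A finite connected graph with at least two vertices is \emph{join-rigid} if
\begin{itemize}
\item the stars of its vertices are pairwise distinct maximal joins, and
\item the complement of every maximal join is non-empty and connected.
\end{itemize}
\end{definition}

Atomic graphs are join-rigid, and so is a random graph with probability tending to one (Proposition~\ref{prop:Many}).

\begin{thm}\label{thm:Classification}
Let $\Gamma_1,\Gamma_2$ be join-rigid graphs, and let $\mathcal G=\{G_u\}$ and $\mathcal H=\{H_u\}$ be collections of infinite finitely generated groups indexed by their vertices. The groups $\Gamma_1\mathcal G$ and $\Gamma_2\mathcal H$ are quasi-isometric if and only if there is an isomorphism $\sigma\colon\Gamma_1\to\Gamma_2$ such that $G_u$ and $H_{\sigma(u)}$ are bi-Lipschitz equivalent for every vertex $u$.
\end{thm}

For example, a graph product of infinite finitely generated groups over a pentagon is never quasi-isometric to one over a hexagon, although the complexes of \cite{AGM} are homotopy equivalent to a circle in both cases. For non-amenable vertex-groups, ``bi-Lipschitz equivalent'' can be replaced with ``quasi-isometric'' \cite{Whyte}. In general it cannot. The groups $\mathbb Z_3\wr\mathbb Z$ and $\mathbb Z_3^2\wr\mathbb Z$ are commensurable but not bi-Lipschitz equivalent \cite{Dymarz}, so the graph products of five copies of each over a pentagon are not quasi-isometric.

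Theorem~\ref{thm:Classification} comes from a description of all the quasi-isometries. Let $\QM(\Gamma,\mathcal G)$ be the Cayley graph of $\Gamma\mathcal G$ with respect to all the non-trivial elements of the vertex-groups. This is a quasi-median graph \cite{QM}. It is not locally finite, and it does not see the geometry of the vertex-groups.

\begin{thm}\label{thm:Rigidity}
Let $\Gamma_1\mathcal G$ and $\Gamma_2\mathcal H$ be as in Theorem~\ref{thm:Classification}. For every $K\geq1$, there is $M\geq0$ such that every $K$-quasi-isometry $f\colon\Gamma_1\mathcal G\to\Gamma_2\mathcal H$ is at distance at most $M$ from a graph isomorphism
\[\QM(\Gamma_1,\mathcal G)\to\QM(\Gamma_2,\mathcal H).\]
This is the only isomorphism at finite distance from $f$. It sends cosets of vertex-groups to cosets of vertex-groups, and cosets of maximal join subgroups to cosets of maximal join subgroups.
\end{thm}

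The last assertion answers the question of \cite{AGM} for join-rigid graphs. We do not settle it for all graphs; see Section~\ref{section:Questions}. Theorem~\ref{thm:Rigidity} also constrains every group in the quasi-isometry class, in the way that \cite{HK} does for right-angled Artin groups.

\begin{cor}\label{cor:Action}
Let $\Gamma\mathcal G$ be a graph product of infinite finitely generated groups over a join-rigid graph. Every finitely generated group $A$ quasi-isometric to $\Gamma\mathcal G$ acts on $\QM(\Gamma,\mathcal G)$ with finite vertex-stabilisers and finitely many orbits of vertices. For every complete subgraph $\Lambda\subset\Gamma$, the stabiliser in $A$ of any coset of $\prod_{u\in\Lambda}G_u$ is finitely generated and quasi-isometric to this product.
\end{cor}

\paragraph{Strategy of the proof.}
The main step is to show that a quasi-isometry $f$ sends the carrier $P$ of a hyperplane close to a carrier. We use only two properties of $P$: it is a product, and it separates the group into pieces that remain connected far from $P$. Separation shows that, if $f(P)$ enters one of the pieces cut out by a carrier of the target beyond a fixed depth, then it enters this piece arbitrarily deeply.

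We call a point of $P$ \emph{regular} if, near this point, $f$ agrees with a quasi-isometry that does send $P$ close to a carrier. The other points are \emph{singular}. A second separation argument shows that the image of a non-empty singular set cannot stay near a product, and that it goes arbitrarily far beyond the first of two strongly separated hyperplanes once it is well beyond the second. Compactness of the space of quasi-isometries then forces it to follow an infinite chain of strongly separated hyperplanes with bounded gaps. This is impossible inside the image of a product.

Several ingredients have earlier sources. Recognising subgroups through coarse separation goes back to \cite{Papasoglu}; see \cite{BGT} for recent work on right-angled Artin groups. The divergence estimate of Lemma~\ref{lem:Chain} follows \cite{BC}, Claim~\ref{claim:TwoSides} is modelled on the essential cores of \cite{CS}, and the compact space of quasi-isometries is Gromov's \cite{Gromov}. Rebuilding a bijection from the images of standard subspaces is the final step of \cite{BKS,HuangI} as well.

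\section{Preliminaries on quasi-median geometry}

From now on, all vertex-groups are infinite and come with finite generating sets. A graph product $G=\Gamma\mathcal G$ is endowed with the word metric $d$ given by the union of these sets. We use $\QM(\Gamma,\mathcal G)$ only for combinatorial notions. \emph{Distances, balls, paths and connectedness always refer to the locally finite Cayley graph defining $d$.}

\subsection{Hyperplanes and the word metric}

For $\Lambda\subset\Gamma$, let $\langle\Lambda\rangle$ be the subgroup generated by the $G_u$ with $u\in\Lambda$. A \emph{coset of type $\Lambda$} is a left coset of $\langle\Lambda\rangle$, and the word \emph{coset} always refers to a set of this form. The \emph{cliques} of $\QM(\Gamma,\mathcal G)$ are the cosets $gG_u$.

A \emph{hyperplane} is a class of edges for the equivalence relation generated by lying in a common triangle or being opposite in an induced square. The hyperplane $J$ containing the edges of $gG_u$ is \emph{the hyperplane of type $u$ at $g$}. Its \emph{carrier} is $N(J)=g\langle\st(u)\rangle$, and its \emph{fibres} are the cosets of type $\lk(u)$ in $N(J)$. Its \emph{sectors} are the components left by deleting its edges from $\QM(\Gamma,\mathcal G)$. It \emph{crosses} a set if this set meets two sectors. Two distinct hyperplanes are \emph{transverse} if each crosses the carrier of the other.

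The following facts are standard consequences of the normal form theorem. See \cite[Sections~2, 3 and~8]{QM} and \cite[Sections~2 and~4]{AGM}.

\begin{prop}\label{prop:Facts}
\begin{enumerate}
\item[(i)] A hyperplane $J$ crosses $N(J')$ if and only if $J'$ crosses $N(J)$. If $J$ and $J'$ are transverse, their types are adjacent and every sector of $J$ meets every sector of $J'$. Two hyperplanes at the same point are transverse if their types are adjacent.
\item[(ii)] Each sector of $J$ contains exactly one fibre, which meets each clique of $J$ in one point. A path leaving the sector passes through this fibre. Any two cliques of $J$ are parallel, and so are any two fibres. Identifying the sectors with the points of a clique of $J$ defines a pseudo-metric $d_J$ on $G$, and $d=\sum_Jd_J$. The distance in $\QM(\Gamma,\mathcal G)$ between two vertices is the number of hyperplanes separating them.
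\item[(iii)] Let $Y$ be a sector or a coset. Then $Y$ is connected, and it has a $1$-Lipschitz nearest-point projection $\proj_Y$, which sends every sector meeting $Y$ into itself. Moreover, $d(x,Y)$ is the sum of the $d_J(x,Y)$ over the hyperplanes $J$ that do not cross $Y$.
\item[(iv)] If $Y,Z$ are cosets of types $\Lambda,\Lambda'$, then $\proj_Y(Z)$ is a coset whose type is contained in $\Lambda\cap\Lambda'$. It is crossed exactly by the hyperplanes crossing both $Y$ and $Z$. For $y\in Y$, we have $d(y,Z)=d(y,\proj_Y(Z))+d(Y,Z)$.
\end{enumerate}
\end{prop}

We record two consequences.

\begin{lemma}\label{lem:Move}
Let $Y$ be a coset. Suppose that the hyperplane $J$ of type $w$ at $x$ does not cross $Y$. Then $xG_w$ contains a geodesic ray $(x_t)$ from $x$ such that $d_J(x_t,Y)\geq t/3$ and $d(x_t,Y)\geq d(x,Y)/2$ for all $t$.
\end{lemma}

\begin{proof}
Let $o$ be the projection of $Y$ to $xG_w$, and set $a=d(x,o)$. Take a bi-infinite geodesic of $xG_w$ through $x$. Its two halves cannot both come at distance less than $a/2$ from $o$. Along one of them, therefore, $d(x_t,o)\geq\max(a/2,t-a)\geq t/3$. The other terms in the formula for $d(x_t,Y)$ do not depend on $t$.
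\end{proof}

\begin{lemma}\label{lem:Helly}
Consider a family of pairwise intersecting sectors, all at distance at most $R$ from a point $x$. If at most $n$ of them miss $x$, then some point at distance at most $nR$ from $x$ belongs to all of them.
\end{lemma}

\begin{proof}
Project $x$ successively to the sectors that miss it. By Proposition~\ref{prop:Facts}(iii), no projection increases the distance to a sector of the family.
\end{proof}

\subsection{Maximal products and their branches}

In the rest of this section, $\Gamma$ is join-rigid.

\begin{lemma}\label{lem:Graph}
Let $\Lambda\subset\Gamma$ be a maximal join and let $u,w$ be distinct vertices.
\begin{enumerate}
\item[(i)] $\lk(u)$ is not contained in $\st(w)$.
\item[(ii)] $\Gamma\setminus\Lambda$ has at least two vertices.
\item[(iii)] If $\lk(u)\subset\Lambda$, then $\Lambda=\st(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lk(u)\subset\st(w)$, then either $\st(u)\subset\st(w)$, or $\st(u)\cup\{w\}$ is a join larger than $\st(u)$. Both are excluded, which proves (i).

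Suppose that $\Gamma\setminus\Lambda=\{y\}$. As $\Gamma$ is not a join, some $v\in\Lambda$ is not adjacent to $y$. Any such vertex has its star in $\Lambda$, hence equal to $\Lambda$, so $v$ is unique. Thus $\lk(v)\subset\lk(y)$, contradicting (i). This proves (ii).

Finally, $\Gamma\setminus\Lambda$ is connected, so by (ii) it has no isolated vertex. Hence $\lk(u)\subset\Lambda$ implies $\st(u)\subset\Lambda$, and equality follows by maximality.
\end{proof}

A \emph{maximal product} is a coset whose type is a maximal join. Carriers are maximal products.

\begin{lemma}\label{lem:Direction}
Let $Y$ be a maximal product and $J$ a hyperplane of type $u$ with $N(J)\neq Y$. There is $w\in\lk(u)$ such that no hyperplane of type $w$ transverse to $J$ crosses $Y$. Consequently, for every integer $r\geq0$, every point of $N(J)$ is within $3r$ of a point of $N(J)$ at distance at least $r$ from $Y$.
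\end{lemma}

\begin{proof}
If $\lk(u)$ is not contained in the type of $Y$, take $w$ outside this type. Otherwise, by Lemma~\ref{lem:Graph}(iii), $Y$ and $N(J)$ are distinct cosets of $\langle\st(u)\rangle$. The first hyperplane $J_0$ met by a shortest path from $Y$ to $N(J)$ separates them and has type $u'\notin\st(u)$. Any hyperplane crossing both $Y$ and $N(J)$ is transverse to $J_0$, so we can take $w\in\lk(u)\setminus\st(u')$. The last assertion follows from Lemma~\ref{lem:Move}.
\end{proof}

\begin{definition}
Let $Y$ be a maximal product. If $Y=N(J)$ is a carrier, its \emph{branches} are the sets $\s\setminus Y$, where $\s$ is a sector of $J$. Otherwise, its only \emph{branch} is $G\setminus Y$. The \emph{depth} of a point in a branch, or in a sector of $J$, is its distance to $Y$.
\end{definition}

\begin{prop}\label{prop:Branch}
For $r\geq1$, any two points of depth at least $2r$ in a branch are joined by a path of points of depth at least $r$ in this branch.
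\end{prop}

\begin{proof}
Let $\Lambda$ be the type of $Y$. Call a hyperplane \emph{free} if it does not cross $Y$. For $z\in G$, let $T(z)\subset\Gamma$ be the set of types of the free hyperplanes at $z$.

\begin{claim}\label{claim:Types}
The graph $T(z)$ is connected and contains $\Gamma\setminus\Lambda$. It meets $\st(w)$ for every vertex $w$, except when $z\in Y$ and $\Lambda=\st(w)$.
\end{claim}

If $z\in Y$, then $T(z)=\Gamma\setminus\Lambda$ and the claim is clear. Otherwise, the first hyperplane met by a geodesic from $\proj_Y(z)$ to $z$ has a type $u\notin\Lambda$. It separates $z$ from $Y$, so it is transverse to every hyperplane at $z$ that crosses $Y$. Thus $T(z)$ contains the complement of $\Lambda\cap\lk(u)$. By Lemma~\ref{lem:Graph}(i), it contains a neighbour of every vertex other than $u$, and it contains $u$. Every vertex of $\Lambda$ has a neighbour in the connected graph $\Gamma\setminus\Lambda$, unless $\Lambda$ is its star. There is at most one such exception, and it has a neighbour in $T(z)$. This proves Claim~\ref{claim:Types}.

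Let $x,y$ be our two points. Join them by a path, chosen inside their sector if $Y$ is a carrier. The hyperplanes with types in $\st(w)$ are the same at the two ends of an edge labelled by $G_w$. By Claim~\ref{claim:Types}, the free hyperplanes at the vertices of the path therefore form a connected graph under transversality. This graph has at least two vertices by Lemma~\ref{lem:Graph}(ii).

For a free hyperplane $J$, set $\Phi(J)=\{z\mid d_J(z,Y)\geq r\}$. This is a non-empty union of sectors, and its points are at distance at least $r$ from $Y$. If $J$ and $J'$ are transverse, then $\Phi(J)\cup\Phi(J')$ is connected by Proposition~\ref{prop:Facts}(i). So the sets $\Phi(J)$ attached to our path all lie in one component of $\{z\mid d(z,Y)\geq r\}$. By Lemma~\ref{lem:Move}, this component contains $x$ and $y$. It misses $Y$, so it lies in their branch.
\end{proof}

\subsection{Chains of hyperplanes}

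Two hyperplanes are \emph{strongly separated} if no hyperplane crosses both of their carriers.

\begin{lemma}\label{lem:Strong}
Let $\s_0\supsetneq\cdots\supsetneq\s_m$ be sectors of hyperplanes $J_0,\dots,J_m$ whose types are not all contained in one join. Then $J_0$ and $J_m$ are strongly separated.
\end{lemma}

\begin{proof}
If $J$ crosses $N(J_0)$ and $N(J_m)$, then every $J_k$ crosses $N(J)$. So all the types lie in the star of the type of $J$.
\end{proof}

\begin{definition}
An \emph{$s$-chain} is a sequence of points $y_k$, indexed by an interval of $\mathbb Z$, for which $d(y_k,y_{k+1})\leq s$ and there are hyperplanes $J_k$ such that $y_k\in N(J_k)$, the hyperplanes $J_k$ and $J_{k+1}$ are strongly separated, and $J_k$ separates $N(J_{k-1})$ from $N(J_{k+1})$.
\end{definition}

If $\Lambda\subset\Gamma$ is not contained in a join, then its opposite graph is connected and has at least two vertices. So there is a periodic sequence $(u_i)$ in $\Lambda$ which visits every vertex of $\Lambda$ and whose consecutive terms are distinct and non-adjacent. We call it a \emph{tour} of $\Lambda$. Choose a generator of each $G_{u_i}$ and let $g$ be their product over one period. The hyperplanes met by the path spelling $\cdots ggg\cdots$ bound nested sectors, so $(g^k)_{k\in\mathbb Z}$ is a chain by Lemma~\ref{lem:Strong}. By Lemma~\ref{lem:Graph}(ii), this applies to $\Lambda=\Gamma\setminus\{v\}$ for every vertex $v$.

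A \emph{$K$-quasi-isometric embedding} has multiplicative and additive constants $K$. It is a \emph{$K$-quasi-isometry} if its image is moreover $K$-dense.

\begin{lemma}\label{lem:Chain}
Let $Q\subset G$ be the image of a $K$-quasi-isometric embedding of a product of two infinite finitely generated groups. Let $(y_k)$ be an $s$-chain. If $y_i$ and $y_j$ are within $r$ of $Q$, then $|i-j|$ is bounded in terms of $K$, $s$, $r$ and the product.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:Facts}(iv), $N(J_{k+1})$ projects to a single point of $N(J_k)$, which is within $s$ of $y_k$. Hence a path from $p\in N(J_k)$ to $N(J_{k+1})$ has length at least $d(p,y_k)-s$.

Set $\ell=j-i>0$ and $m=\lfloor(i+j)/2\rfloor$. We have $d(y_i,y_j)\leq s\ell$. Counting hyperplanes shows that $y_i$ and $y_j$ are at distance at least $\ell/2-2$ from $y_m$. A product of two infinite groups has linear divergence (see for instance \cite{DMS}). So there is a small $c>0$, independent of $\ell$, such that for large $\ell$ some path from $y_i$ to $y_j$ has length at most $\ell/c$ and avoids $B(y_m,c\ell)$.

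This path meets the carriers $N(J_k)$ in order. For each $k$ with $|k-m|\leq c\ell/2s$, the subpath between its first visits to $N(J_k)$ and $N(J_{k+1})$ has length at least $c\ell/2-s$. Thus $\ell/c\geq(c\ell/2s)(c\ell/2-s)$, which bounds $\ell$.
\end{proof}

\section{Quasi-isometries preserve carriers}

In this section, $G=\Gamma_1\mathcal G$ and $H=\Gamma_2\mathcal H$ are graph products over join-rigid graphs, and $K\geq1$ is fixed. A constant is \emph{uniform} if it depends only on $G$, $H$ and $K$. Given a $K$-quasi-isometry $f\colon G\to H$, we write $\bar f$ for a map such that $d(f\bar f(z),z)\leq K$ for all $z\in H$. It is a quasi-isometry with uniform constants. Our goal is the following statement.

\begin{thm}\label{thm:Carriers}
Every $K$-quasi-isometry $G\to H$ sends every carrier at uniformly bounded Hausdorff distance from a carrier.
\end{thm}

After a translation, it suffices to consider a subgroup $P=\langle\st(v)\rangle$. We fix $P$, and we write $J$ for the hyperplane of which it is the carrier.

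\subsection{Straight quasi-isometries}

There is a uniform constant $C_0$ with the following property. If $z\in H$ is at distance more than $C_0$ from $f(P)$, then all the $g\in G$ with $d(f(g),z)\leq K+1$ lie in a single sector of $J$. Indeed, these points form a set of uniformly bounded diameter that is far from $P$. We call this sector the \emph{colour} of $z$. Two adjacent points that have colours have the same colour.

Fix a bi-infinite chain $(y_k)$ in $\langle\Gamma_1\setminus\{v\}\rangle$ with $y_0=1$. For $x\in P$, the chain $(xy_k)$ lies in the sector of $J$ that contains $x$. Let $Y\subset H$ be a maximal product. Applying Lemma~\ref{lem:Chain} to $\bar f(Y)$ gives, for every $r$, a number $n(r)$, uniform for fixed $r$, such that
\begin{equation}\label{eq:Leave}
\mathrm{diam}\,\{k\in\mathbb Z\mid d(f(xy_k),Y)\leq r\}\leq n(r).
\end{equation}

\begin{lemma}\label{lem:Deep}
There is a uniform constant $C_1$ with the following property. Let $B$ be a branch of a maximal product $Y\subset H$. If $Y$ is not a carrier, or if $f(P)$ contains a point of depth at least $C_1$ in $B$, then $f(P)$ contains points of arbitrarily large depth in $B$.
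\end{lemma}

\begin{proof}
Let $x\in P$, with $f(x)$ of depth at least $C_1$ in $B$ if $Y$ is a carrier. Let $x'=xa$, where $a$ is a non-trivial generator of $G_v$. The chains $(xy_k)$ and $(x'y_k)$ lie in distinct sectors of $J$. We claim that the image of each contains arbitrarily deep points of $B$.

If $Y$ is not a carrier, this follows from \eqref{eq:Leave}. Otherwise, let $s'$ be a uniform bound on the distances between the images of consecutive points of the chains. If $C_1$ is large, then $d(f(xy_k),Y)>s'$ whenever $|k|\leq n(s')$. By \eqref{eq:Leave}, the indices for which this inequality fails all have the same sign. So the image of one half of the chain stays in $B$, and its depth tends to infinity by \eqref{eq:Leave} again. The same holds for $x'$, which proves the claim.

Given $r>C_0$, take a point of depth at least $2r$ in $B$ on the image of each chain. Join them by a path of depth at least $r$, using Proposition~\ref{prop:Branch}. If the path stayed at distance more than $C_0$ from $f(P)$, its endpoints would have the same colour, which is false. So $f(P)$ contains a point of depth at least $r-C_0$ in $B$.
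\end{proof}

We say that $f$ is \emph{straight} if $f(P)$ lies in some bounded neighbourhood of a maximal product.

\begin{prop}\label{prop:Straight}
There is a uniform integer $C\geq\max(K,C_0,C_1)$ such that the following holds. If $f(P)$ lies in a bounded neighbourhood of a maximal product $Y$, then $Y$ is the carrier of a hyperplane $J'$. Moreover, there is a bijection $f_*$ from the sectors of $J$ to the sectors of $J'$ such that, for every sector $\s$ of $J$:
\begin{enumerate}
\item[(i)] $f$ sends the points of depth at least $C$ in $\s$ into $f_*\s$, and the points of depth at least $C$ in $f_*\s$ have colour $\s$;
\item[(ii)] $f$ sends the fibre of $\s$ at Hausdorff distance at most $C$ from the fibre of $f_*\s$.
\end{enumerate}
In particular, $f(P)$ is at Hausdorff distance at most $C$ from $Y$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:Deep}, $Y$ is a carrier $N(J')$ and $f(P)$ lies in its $C_1$-neighbourhood. Set $r=2(C_0+C_1+1)$. By Proposition~\ref{prop:Branch}, all the points of depth at least $r$ in a sector $\s'$ of $J'$ have the same colour $c(\s')$.

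Let $\s$ be a sector of $J$, with fibre $F$, and let $x\in F$. By \eqref{eq:Leave}, one of the points $f(xy_k)$ with $0\leq k\leq n(r)+1$ has depth at least $r$ in some sector $\s'$. Then $c(\s')=\s$, and the fibre $F'$ of $\s'$ passes uniformly close to $f(x)$. Do the same with a neighbour of $x$ in another fibre of $J$. This gives a sector $\s''$ with $c(\s'')\neq\s$, whose fibre is at uniformly bounded Hausdorff distance from $F'$.

Every point of a fibre is at distance $r$ from a point of depth $r$ in its sector. So every point of $F'$ is uniformly close both to a point of colour $\s$ and to a point of another colour. Since a path leaving $\s$ meets $F$, it follows that $F'$ lies in a uniform neighbourhood of $f(F)$.

Consequently, $f$ sends the deep points of $\s$ far from $F'$. By Proposition~\ref{prop:Branch}, there is a uniform $r'$ such that the points of depth at least $r'$ in $\s$ are sent either all into $\s'$ or all outside $\s'$. Now let $\s'''$ be any sector with $c(\s''')=\s$. Its very deep points are far from $f(P)$ and have colour $\s$, so it contains the images of arbitrarily deep points of $\s$. Taking $\s'''=\s'$ shows that the first alternative holds. It follows that $\s'''=\s'$ in all cases. Thus $c$ is a bijection, and its inverse $f_*$ satisfies (i).

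Finally, every point of $F$ is uniformly close to a point of depth $r'$ in $\s$ and to a point of depth $r'$ in another sector. One of their images lies in $\s'$ and the other does not. So $f(F)$ lies in a uniform neighbourhood of $F'$, which proves (ii).
\end{proof}

\subsection{Regular and singular points}

Fix $C$ as in Proposition~\ref{prop:Straight}. Choose a uniform $R_0$ such that, for every $K$-quasi-isometry $f$ and every $x\in G$, the preimage of $B(f(x),1000C)$ lies in $B(x,R_0)$.

\begin{definition}
A point $x\in P$ is \emph{regular} for $f$ if some straight $K$-quasi-isometry $f'$ agrees with $f$ on $B(x,R_0)$. The carrier close to $f'(P)$ is then a \emph{model} at $x$. The other points of $P$ are \emph{singular}. We write $\Sigma(f)\subset H$ for the image of the set of singular points.
\end{definition}

If $Y$ is a model at $x$, Proposition~\ref{prop:Straight} applied to $f'$ gives the following two properties.
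\begin{itemize}
\item[(M1)] For $z\in B(f(x),100C)$, we have $|d(z,f(P))-d(z,Y)|\leq C$.
\item[(M2)] Two points of $B(f(x),100C)$ that are at distance more than $2C$ from $f(P)$, and lie in the same branch of $Y$, have the same colour.
\end{itemize}

\begin{lemma}\label{lem:Propagation}
Let $x$ be a regular point with model $Y$.
\begin{enumerate}
\item[(i)] If $x'$ is regular and $d(f(x),f(x'))\leq20C$, then every model at $x'$ equals $Y$.
\item[(ii)] Let $Z\subset Y$ be a connected set that meets $B(f(x),10C)$ and is at distance more than $C$ from $\Sigma(f)$. Then every point of $Z$ is within $C$ of the image of a regular point with model $Y$.
\item[(iii)] If $\Sigma(f)$ is empty, then $f$ is straight.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $Y'\neq Y$ is a model at $x'$. By Lemma~\ref{lem:Direction}, some $z\in Y'$ within $10C$ of $f(x')$ satisfies $d(z,Y)>2C$. But (M1) at $x'$ gives $d(z,f(P))\leq C$, and then (M1) at $x$ gives $d(z,Y)\leq2C$. This proves (i).

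By (M1), a point of $Z\cap B(f(x),10C)$ is within $C$ of some $f(x')$ with $x'\in P$. The point $x'$ is regular, and its model is $Y$ by (i). Assertion (ii) follows by induction along paths in $Z$. If all the points of $P$ are regular, they have the same model by (i), which proves (iii).
\end{proof}

The next lemma is the core of the argument. It extends a model across the singular set.

\begin{lemma}\label{lem:Transport}
Let $Y\subset H$ be a maximal product, $Y'\neq Y$ a carrier, and $D\geq0$ an integer. Assume that
\begin{itemize}
\item the points of $Y'$ at distance more than $D$ from $Y$ are at distance more than $10C$ from $\Sigma(f)$;
\item $Y'$ is the model at a regular point $x$ with $d(f(x),Y)>2D+C$.
\end{itemize}
Then $f$ is straight.
\end{lemma}

\begin{proof}
Write $Y'=N(J')$. Call a clique of $J'$ \emph{remote} if it is at distance more than $D$ from $Y$. Let $w$ be given by Lemma~\ref{lem:Direction}. For any $y\in Y'$, the ray of $yG_w\subset Y'$ given by Lemma~\ref{lem:Move} reaches a remote clique after $3(D+1)$ steps. So every clique of $J'$ is within Hausdorff distance $3(D+1)$ of a remote one.

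Let $\pi$ be the projection of $G$ to the clique $G_v$ of $J$.

\begin{claim}\label{claim:Unbounded}
The map $\pi\bar f$ is unbounded on every clique of $J'$.
\end{claim}

Start the ray above at a point $y\in Y'$ within $C$ of $f(x)$. It stays at distance more than $D$ from $Y$, and it reaches a remote clique $A_0$. By Lemma~\ref{lem:Propagation}(ii), the model $Y'$ occurs along $A_0$.

Suppose that $z\in A_0$ is within $C$ of $f(x_1)$, where $x_1$ is regular with model $Y'$. Let $F$ be a fibre of $J$ containing a neighbour of $x_1$. Apply Proposition~\ref{prop:Straight}(ii) to the straight map that agrees with $f$ near $x_1$. The fibre of $J'$ corresponding to $F$ meets $A_0$ at a point within $4C$ of $z$. This point is within $C$ of $f(x_2)$ for some $x_2\in F$, and $x_2$ is again regular with model $Y'$.

By induction, $A_0$ comes within $C$ of the image of every fibre of $J$. So $\pi\bar f$ is unbounded on $A_0$. The cliques of $J'$ are at finite Hausdorff distance from each other, so Claim~\ref{claim:Unbounded} follows.

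\begin{claim}\label{claim:Remote}
Every remote clique $A$ lies in the $4C$-neighbourhood of $f(P)$.
\end{claim}

Call a point of $A$ \emph{near} if it is within $2C$ of $f(P)$, and \emph{far} otherwise. A near point $z$ is within $2C$ of some $f(x_z)$, where $x_z$ is regular. Let $Y_z$ be the model at $x_z$. Then $d(z,Y_z)\leq3C$.

Suppose first that $J'$ crosses some $Y_z$. The projection of $A$ to $Y_z$ is then a clique of $J'$, at Hausdorff distance at most $3C$ from $A$. By Lemma~\ref{lem:Propagation}(ii), this clique lies in the $C$-neighbourhood of $f(P)$, and the claim holds.

Suppose now that $J'$ crosses no $Y_z$. We will contradict Claim~\ref{claim:Unbounded}. Let $z$ be a near point. The clique $A$ lies in a single sector of the hyperplane whose carrier is $Y_z$. Moreover, $Y_z$ projects to a single point $z_0\in A$, and
\[d(z',Y_z)=d(z',z_0)+d(z_0,Y_z)\quad\text{for all }z'\in A.\]
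In particular $d(z,z_0)\leq3C$. By (M1), the points of $A$ at distance $4C$ from $z_0$ are far. So every point of $A$ is within $7C$ of a far point.

Next, take two far points at distance at most $15C$, and a geodesic between them in $A$. If all its points are far, they all have the same colour. If it contains a near point $z$, then our two points have the same colour by (M2) at $x_z$. Since $A$ is connected, all the far points therefore have the same colour. Thus $\bar f(A)$ lies in a bounded neighbourhood of one sector of $J$, and $\pi\bar f$ is bounded on $A$. This contradiction proves Claim~\ref{claim:Remote}.

It follows that $Y'$ lies in a bounded neighbourhood of $f(P)$, so $\bar f(Y')$ lies in a bounded neighbourhood of $P$. By Proposition~\ref{prop:Straight}, applied to $\bar f$ and the carrier $Y'$, these two sets are at finite Hausdorff distance. Hence $f$ is straight.
\end{proof}

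\begin{prop}\label{prop:Escape}
Assume that $f$ is not straight.
\begin{enumerate}
\item[(i)] $\Sigma(f)$ does not lie in a bounded neighbourhood of a maximal product.
\item[(ii)] Let $\s_1\supset\s_2$ be sectors of strongly separated hyperplanes $J_1,J_2$ of $H$. If $f(P)$ contains a point of depth at least $C$ in $\s_2$, then $\Sigma(f)$ contains points of arbitrarily large depth in $\s_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\Sigma(f)$ lies in a bounded neighbourhood of a maximal product $Y$. As $f$ is not straight, $f(P)$ has points arbitrarily far from $Y$. Those that are far enough are images of regular points, and their models differ from $Y$. This contradicts Lemma~\ref{lem:Transport}, and (i) follows.

For (ii), suppose that the points of $\Sigma(f)\cap\s_1$ have bounded depth. By Lemma~\ref{lem:Deep}, there is $x\in P$ such that $f(x)$ is as deep as we like in $\s_2$, hence in $\s_1$. Then $x$ is regular. Its model $Y'$ meets $\s_2$. If $J_1$ crossed $Y'$, so would $J_2$, and the hyperplane of $Y'$ would cross both $N(J_1)$ and $N(J_2)$. So $Y'\subset\s_1$. Lemma~\ref{lem:Transport} now applies with $Y=N(J_1)$, and gives a contradiction.
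\end{proof}

\subsection{There are no singular points}

\begin{proof}[Proof of Theorem~\ref{thm:Carriers}]
By Proposition~\ref{prop:Straight}, it suffices to prove that every $K$-quasi-isometry is straight. Suppose otherwise. Let $\Lambda\subset\Gamma_2$ be minimal such that, for some non-straight $K$-quasi-isometry $f$, the set $\Sigma(f)$ lies within some finite distance $D$ of a coset of type $\Lambda$. The case $\Lambda=\Gamma_2$ is allowed. By Proposition~\ref{prop:Escape}(i), $\Lambda$ is not contained in a join.

Let $\Omega$ be the set of $K$-quasi-isometries $f$ such that $f(1)=1$, the point $1$ is singular, and $\Sigma(f)$ lies within $D$ of some coset of type $\Lambda$. No element of $\Omega$ is straight. If $x$ is singular for $f\in\Omega$, the \emph{rebased} map $g\mapsto f(x)^{-1}f(xg)$ also belongs to $\Omega$, and its set $\Sigma$ is $f(x)^{-1}\Sigma(f)$. Rebasing our initial map at a singular point, which exists by Lemma~\ref{lem:Propagation}(iii), shows that $\Omega$ is non-empty.

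For every $R$, the set $\Sigma(f)\cap B(1,R)$ depends only on the restriction of $f$ to a finite ball. Also, only finitely many cosets meet $B(1,D)$. So $\Omega$ is compact for pointwise convergence. Compactness and rebasing give the following principle.
\begin{itemize}
\item[$(*)$] Consider a property of finite subsets of $H$ that is invariant under left translations. If every $\Sigma(f)$ with $f\in\Omega$ has a subset with this property, then there is $R$ such that, for all $f\in\Omega$ and $y\in\Sigma(f)$, the set $\Sigma(f)\cap B(y,R)$ has such a subset.
\end{itemize}

\begin{claim}\label{claim:TwoSides}
For all $f\in\Omega$, $u\in\Lambda$ and $r\geq1$, some hyperplane of type $u$ has two sectors in which $\Sigma(f)$ has points of depth at least $r$.
\end{claim}

Call such a sector \emph{deep}, and suppose that each hyperplane of type $u$ has at most one deep sector. By Proposition~\ref{prop:Escape}(i), no set $\Sigma(f')$ with $f'\in\Omega$ lies in the $r$-neighbourhood of a carrier. Only finitely many carriers meet $B(1,r)$, so the same is true of some finite subset of $\Sigma(f')$. By $(*)$, there is $R$ such that every hyperplane $J'$ of type $u$ has a deep sector $\s(J')$, and every point of $\Sigma(f)$ is within $R$ of $\s(J')$.

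These sectors pairwise intersect. Indeed, hyperplanes of type $u$ are never transverse. If $\s(J')$ and $\s(J'')$ were disjoint, a point of depth at least $r$ in $\s(J'')$ would have depth at least $r$ in a second sector of $J'$.

If $y\in\Sigma(f)$ is not in $\s(J')$, then $N(J')$ meets $B(y,R)$. This happens for a number of hyperplanes that is bounded independently of $y$. By Lemma~\ref{lem:Helly}, $\Sigma(f)$ lies in a bounded neighbourhood of the intersection of all the $\s(J')$. No hyperplane of type $u$ crosses this intersection, so it lies in a coset of type $\Gamma_2\setminus\{u\}$. By Proposition~\ref{prop:Facts}(iv), $\Sigma(f)$ then lies in a bounded neighbourhood of a coset whose type is contained in $\Lambda\setminus\{u\}$. This contradicts the minimality of $\Lambda$ and proves Claim~\ref{claim:TwoSides}.

Fix a tour $(u_i)$ of $\Lambda$, of period $m$.

\begin{claim}\label{claim:Step}
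For every $r\geq1$, there is $R(r)$ with the following property. Let $f\in\Omega$, and let $y\in\Sigma(f)$ have depth at least $R(r)$ in a sector $\s$ of a hyperplane of type $u_i$. Then some $y'\in\Sigma(f)$ has depth at least $r$ in a sector $\s'\subsetneq\s$ of a hyperplane $J'$ of type $u_{i+1}$, where both $y'$ and a point of $N(J')$ lie in $B(y,R(r))$.
\end{claim}

By Claim~\ref{claim:TwoSides} and $(*)$, we can choose $R(r)$ so that $B(y,R(r)-1)$ contains two points of $\Sigma(f)$ of depth at least $r$ in distinct sectors of a hyperplane $J'$ of type $u_{i+1}$. This ball is connected, so it meets $N(J')$, and it lies in $\s$. The hyperplane $J'$ is neither equal nor transverse to the hyperplane of $\s$. So the carrier of the latter lies in a single sector of $J'$, and every other sector of $J'$ is strictly contained in $\s$. One of our two points lies in such a sector. This proves Claim~\ref{claim:Step}.

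Set $r_{2m}=C$ and $r_{i-1}=R(r_i)$ for $1\leq i\leq2m$. Set $\rho=r_0$ and $\rho'=r_0+\cdots+r_{2m}$. Fix $f\in\Omega$. Call a pair $(\s,y)$ \emph{admissible} if $\s$ is a sector of a hyperplane of type $u_0$ and $y\in\Sigma(f)$ has depth at least $\rho$ in $\s$. Admissible pairs exist by Claim~\ref{claim:TwoSides}.

Let $(\s_0,y)$ be admissible. Applying Claim~\ref{claim:Step} $2m$ times gives sectors
\[\s_0\supsetneq\s_1\supsetneq\cdots\supsetneq\s_{2m},\]
of hyperplanes $J_0,\dots,J_{2m}$ of types $u_0,\dots,u_{2m}$, and a point $y'\in\Sigma(f)$ of depth at least $C$ in $\s_{2m}$. The point $y'$ lies in $B(y,\rho')$, and the carriers of $J_1,\dots,J_{2m}$ meet this ball. By Lemma~\ref{lem:Strong}, $J_m$ is strongly separated from both $J_0$ and $J_{2m}$.

By Proposition~\ref{prop:Escape}(ii), some $y''\in\Sigma(f)$ has depth at least $\rho$ in $\s_m$. We can take $d(y',y'')$ bounded independently of $(\s_0,y)$. Indeed, after rebasing at $y'$, the sectors $\s_m$ and $\s_{2m}$ contain $1$ and their carriers meet $B(1,2\rho')$, so there are only finitely many possibilities for them. For each possibility, Proposition~\ref{prop:Escape}(ii) applies to every element of $\Omega$, and compactness of $\Omega$ gives a bound.

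Thus $(\s_m,y'')$ is a new admissible pair. Both $y''$ and $N(J_m)$ are at bounded distance from $y$, and $J_m$ is strongly separated from $J_0$. Iterating produces an infinite chain in a bounded neighbourhood of $\Sigma(f)\subset f(P)$. Since $P=G_v\times\langle\lk(v)\rangle$, this contradicts Lemma~\ref{lem:Chain}.
\end{proof}

\section{Applications to the large-scale geometry of graph products}

\subsection{From carriers to isomorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:Rigidity}]
By Theorem~\ref{thm:Carriers}, every hyperplane $J$ of $G=\Gamma_1\mathcal G$ determines a hyperplane $f_*J$ of $H=\Gamma_2\mathcal H$ whose carrier is close to $f(N(J))$. It is unique by Lemma~\ref{lem:Direction}. Proposition~\ref{prop:Straight} gives a bijection $f_*$ from the sectors of $J$ to those of $f_*J$. We take the constant $C$ to be the same for all types of hyperplanes. The same construction applied to $\bar f$ gives the inverse maps.

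\begin{claim}\label{claim:Intersect}
If two sectors $\s$ and $\s'$ intersect, then so do $f_*\s$ and $f_*\s'$.
\end{claim}

Let $J,J'$ be the corresponding hyperplanes, of types $u,u'$, and let $x\in\s\cap\s'$. By Lemma~\ref{lem:Graph}(ii), there are vertices $w\notin\st(u)$ and $w'\notin\st(u')$, both distinct from $u$ and $u'$. The set $xG_wG_{w'}$ lies in $\s\cap\s'$. No hyperplane of type $w$ crosses $N(J)$, and no hyperplane of type $w'$ crosses $N(J')$. As $G_w$ and $G_{w'}$ are infinite, Proposition~\ref{prop:Facts}(iii) shows that $xG_wG_{w'}$ contains a point at distance at least $C$ from both carriers. Its image lies in $f_*\s\cap f_*\s'$, which proves Claim~\ref{claim:Intersect}.

Fix $x\in G$, and consider the sectors $f_*\s$, where $\s$ ranges over the sectors containing $x$. They pairwise intersect by Claim~\ref{claim:Intersect}. Each is uniformly close to $f(x)$, because $x$ is uniformly close to a point of depth at least $C$ in $\s$. Each contains $f(x)$, unless the carrier of the hyperplane of $\s$ meets $B(x,C)$. By Lemma~\ref{lem:Helly}, they have a common point $\varphi(x)$ uniformly close to $f(x)$. This point is unique, since any two points are separated by a hyperplane.

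The map $\varphi$ is a bijection, whose inverse is obtained in the same way from $\bar f$. A hyperplane $J$ separates $x$ from $y$ if and only if $f_*J$ separates $\varphi(x)$ from $\varphi(y)$. By Proposition~\ref{prop:Facts}(ii), $\varphi$ is an isomorphism of quasi-median graphs.

Let $\psi$ be any isomorphism at finite distance from $f$. It sends $N(J)$ to a carrier at finite Hausdorff distance from $N(f_*J)$, so it sends $J$ to $f_*J$. By considering deep points, we see that it sends each sector $\s$ to $f_*\s$. Hence $\psi=\varphi$.

An isomorphism sends cliques to cliques, and these are the cosets of vertex-groups. Finally, the hyperplanes crossing a maximal product $Y$ form two non-empty families, such that every member of one is transverse to every member of the other. The same is true for $\varphi(Y)$. So the types of the hyperplanes crossing $\varphi(Y)$ form a join, and $\varphi(Y)$ lies in a maximal product $Y'$. Likewise $\varphi^{-1}(Y')$ lies in a maximal product, which contains $Y$ and hence equals $Y$. Thus $\varphi(Y)=Y'$.
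\end{proof}

\subsection{Classification and rigidity}

\begin{proof}[Proof of Theorem~\ref{thm:Classification}]
Suppose that the groups are quasi-isometric, and let $\varphi$ be given by Theorem~\ref{thm:Rigidity}. After a translation, $\varphi(1)=1$. Being a bijective quasi-isometry between finitely generated groups, $\varphi$ is bi-Lipschitz. It sends the cliques containing $1$ bijectively to the cliques containing $1$, so $\varphi(G_u)=H_{\sigma(u)}$ for some bijection $\sigma$ between the vertex-sets. Two vertices are adjacent exactly when the corresponding hyperplanes at $1$ are transverse, so $\sigma$ is a graph isomorphism. The vertex-groups are isometrically embedded, so $\varphi$ restricts to bi-Lipschitz equivalences between them.

The converse is known (compare \cite{JS,QM}), and we recall the argument. Choose bi-Lipschitz bijections $\varphi_u\colon G_u\to H_{\sigma(u)}$ fixing the identity. Applying them to the syllables of reduced words defines a bijection $\varphi$, by the normal form theorem. Given $g\in\Gamma_1\mathcal G$ and a generator $a\in G_u$, write $g=g'h$, where $h\in G_u$ and no reduced word for $g'$ ends with a syllable in $G_u$. Then $\varphi(g)=\varphi(g')\varphi_u(h)$ and $\varphi(ga)=\varphi(g')\varphi_u(ha)$. So $\varphi$ is Lipschitz, and so is its inverse for the same reason.
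\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Action}]
Let $q\colon A\to\Gamma\mathcal G$ be a quasi-isometry. The maps $x\mapsto q(a\bar q(x))$, for $a\in A$, are quasi-isometries with common constants. By Theorem~\ref{thm:Rigidity}, they are uniformly close to automorphisms $\varphi_a$ of $\QM(\Gamma,\mathcal G)$, and uniqueness gives $\varphi_a\varphi_b=\varphi_{ab}$. The $\varphi_a$ are uniformly bi-Lipschitz for $d$, and the orbit map is a quasi-isometry. So vertex-stabilisers are finite and there are finitely many orbits of vertices.

The cosets whose type is complete are the products of cliques, so they are permuted by $A$. Each vertex lies in only finitely many of them. Hence the stabiliser of such a coset has finitely many orbits on it. The conclusion follows from the \v Svarc--Milnor lemma.
\end{proof}

The classification also applies to right-angled Artin groups with large automorphism groups. Given non-empty finite graphs $\Lambda_u$ indexed by the vertices of $\Gamma$, let $\Gamma[\Lambda]$ be obtained from their disjoint union by adding all the edges between $\Lambda_u$ and $\Lambda_v$ whenever $u$ and $v$ are adjacent.

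\begin{cor}
If $\Gamma$ and $\Gamma'$ are join-rigid, then $A(\Gamma[\Lambda])$ and $A(\Gamma'[\Lambda'])$ are quasi-isometric if and only if there is an isomorphism $\sigma\colon\Gamma\to\Gamma'$ such that $A(\Lambda_u)$ and $A(\Lambda'_{\sigma(u)})$ are quasi-isometric for all $u$.
\end{cor}

\begin{proof}
The group $A(\Gamma[\Lambda])$ is the graph product of the $A(\Lambda_u)$ over $\Gamma$. Two quasi-isometric right-angled Artin groups are either free abelian of the same rank or both non-amenable. In both cases they are bi-Lipschitz equivalent, by \cite{Whyte} in the second. So Theorem~\ref{thm:Classification} applies.
\end{proof}

\subsection{Many join-rigid graphs}

\begin{prop}\label{prop:Many}
\begin{enumerate}
\item[(i)] Let $\Gamma$ be a finite connected graph with at least two vertices and no induced $4$-cycle. If $\mathrm{Out}(A(\Gamma))$ is finite, then $\Gamma$ is join-rigid. In particular, atomic graphs are join-rigid.
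\item[(ii)] For fixed $0<p<1$, the Erd\H{o}s--R\'enyi graph with $n$ vertices and edge-probability $p$ is join-rigid with probability tending to $1$ as $n\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Finiteness of $\mathrm{Out}(A(\Gamma))$ means that no star separates $\Gamma$ and that $\lk(u)\not\subset\st(w)$ for $u\neq w$ (see \cite{HuangI}). In the absence of induced $4$-cycles, one of the two parts of any join is complete, so every join lies in a star. Thus the maximal joins are exactly the stars, and these are distinct. Their complements are connected and non-empty, which proves (i).

By a union bound, the random graph has the following property with probability tending to $1$: for any disjoint sets of vertices $E,E'$ with $|E|+|E'|\leq4$, some other vertex is adjacent to all of $E$ and to none of $E'$. Assume this property. The graph is then connected and its stars are distinct.

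Consider a join with parts $A$ and $B$, and pick $a\in A$ and $b\in B$. Any other vertex that is adjacent to neither $a$ nor $b$ lies outside the join. Such vertices exist, and any two vertices outside the join have a common neighbour of this kind. So the complement of the join is non-empty and connected. Finally, any vertex $v\in A\setminus\{a\}$ has a neighbour of this kind, so its star is not contained in the join. Hence a join containing $\st(v)$ has $\{v\}$ as one of its parts, and therefore equals $\st(v)$. This proves (ii).
\end{proof}

\section{Open questions}\label{section:Questions}

\paragraph{Other graphs.}
Theorem~\ref{thm:Classification} cannot hold for all graphs, as trees show \cite{BN}. Join-rigid graphs give right-angled Artin groups with finite outer automorphism group, but the converse fails. The theorems of \cite{HuangI} and \cite{EH} suggest the following question.

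\begin{question}
Do Theorems~\ref{thm:Classification} and~\ref{thm:Rigidity} hold whenever $\Gamma_1$ and $\Gamma_2$ have at least two vertices and both $\mathrm{Out}(A(\Gamma_1))$ and $\mathrm{Out}(A(\Gamma_2))$ are finite?
\end{question}

The main obstacle is Proposition~\ref{prop:Straight}. In general, a maximal product that is not a carrier may have infinitely many deep complementary components. We do not know how to prevent the image of a carrier from lying inside such a product without being close to a coset. For the same reason, the question of \cite{AGM} on maximal join subgroups remains open for general graphs with arbitrary vertex-groups.

\paragraph{Groups in the quasi-isometry class.}
The action given by Corollary~\ref{cor:Action} need not preserve the types of hyperplanes, even virtually, as far as our proof shows.

\begin{question}
Under which conditions on a join-rigid graph $\Gamma$ and on $\mathcal G$ is every finitely generated group quasi-isometric to $\Gamma\mathcal G$ commensurable to a graph product over $\Gamma$?
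\end{question}

\end{document}
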